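# A quasipolynomial lower bound for finding the sink of an acyclic unique sink orientation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finding the sink of an acyclic unique sink orientation of the $n$-cube requires $n^{\Omega(\log n)}$ vertex queries. The bound holds for randomized and quantum algorithms, even if each query also reveals an objective value. The best previous bound was $\Omega(n^2/\log n)$, for deterministic algorithms only. It follows that there is no polynomial black-box algorithm for unique sink orientations, for completely unimodal functions, or for LP-type problems.

## 1. Introduction

An orientation of the cube $\{0,1\}^n$ is a *unique sink orientation* (USO) if every face has exactly one sink. It is an *AUSO* if it is also acyclic. A *vertex query* returns the directions of all edges at a chosen vertex. The task is to find the sink of the whole cube.

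Since the work of Szabó and Welzl [SW01], the central question has been whether polynomially many queries suffice. A polynomial-time algorithm for USOs would give a strongly polynomial algorithm for linear programming [GS06]. One for AUSOs would do the same for turn-based stochastic games (see [HZ26]). We answer the question in the negative.

### Previous results

For general USOs, the best known upper bounds are $O(1.61^n)$ deterministic queries [SW01] and $O(1.438^n)$ randomized queries (Szabó, Welzl and Rote; see [HZ26]). For AUSOs, Gärtner [G02] obtained $e^{2\sqrt n}$ expected queries using the Random-Facet method of Kalai [K92] and of Matoušek, Sharir and Welzl [MSW96]. Hansen and Zwick [HZ26] recently improved this to $e^{\sqrt{(2+o(1))n}}$. Stochastic games now have quasipolynomial algorithms [O26, SF26], but these are not known to extend to AUSOs.

The best lower bound, with or without acyclicity, was $\Omega(n^2/\log n)$ for deterministic algorithms, due to Schurr and Szabó [SS04]. Hansen and Zwick [HZ26] list improving this bound, and extending it to randomized algorithms, as open problems. To our knowledge, no superlinear bound was known for randomized algorithms. Superpolynomial bounds were known only for particular algorithms, such as Random-Facet [M94, G02] and Random-Edge [MS06, HZ16].

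### New results

An injective function $f:\{0,1\}^n\to\mathbb Z$ is *completely unimodal* if directing every edge towards its smaller value gives an AUSO [W88]. We allow a query at $y$ to return both the edge directions at $y$ and the value $f(y)$. This only strengthens the lower bounds. Logarithms are to base 2.

**Theorem 1.** There are distributions on completely unimodal functions on $\{0,1\}^n$, with values of $O(n\log n)$ bits, for which the following hold.

**(a)** Every randomized or quantum algorithm that finds the sink with constant probability makes at least
$$n^{(1/25-o(1))\log n}$$
queries.

**(b)** Fix $0<\delta<1$; the distribution may depend on $\delta$. Finding any vertex of outdegree at most $n^{1-\delta}$ with constant probability takes at least $n^{(\delta^2/25-o(1))\log n}$ adaptive rounds. This holds even if each round consists of $\exp(n^{(1-\delta)/2}/8)$ parallel classical or quantum queries.

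By Markov's inequality, (a) also bounds the expected number of queries. It applies to general USOs, since these include AUSOs. It also applies to every pivot rule that sees only directions and values, whatever memory or computation it uses.

**Corollary 2.** Solving LP-type problems with $2n$ constraints and combinatorial dimension $n$ requires $n^{\Omega(\log n)}$ violation tests and basis computations, even for randomized algorithms.

These are results about the oracle models. They give no lower bound for explicitly presented linear programs or games.

### Idea of the proof

We split the coordinates into blocks. At each vertex, every block has a *target*, and the outgoing edges are those that move a block towards its target. We maintain a strong form of hardness: it is hard even to find a vertex at which few blocks are far from their targets.

From such a family on $m$ blocks we build one on $2m$ blocks. In it, $K$ independent copies must be solved one after another, largely on the same coordinates. By the strong hardness, a small random group of blocks suffices to test whether the current copy has been solved. If the test succeeds, the group is steered to a secret key. When it arrives, the other blocks are released to host the next copy.

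Two difficulties arise when we iterate this.

1. Having solved a copy, an algorithm can learn the group, hold it away from its key, and keep everything else solved. This gives a vertex with few far blocks and destroys the invariant. We therefore partition all blocks of the copy into $2K$ groups, any of which can start the next copy. Each group that is held back uses up some space but contributes far blocks. All $K$ copies share one budget of space, so by the time it is exhausted many blocks are far.

2. The steering must preserve the AUSO property, and it must be invisible until the copy is solved. We therefore build each copy so that its targets are constant on certain cones leading to the keys of the enclosing levels. We then show that the parts of the construction that depend on those keys are very hard to hit.

Each level costs only a constant factor in the parameters. This allows $\Theta(\log n)$ levels, most of which multiply the hardness by $n^{\Omega(1)}$.

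The pairwise criterion (U) below comes from [SW01]. Products, reorientation of subcubes, and restarting an instance inside a subcube are used in [SS04, MS06]. The last step is a hybrid argument [BBBV97] in which one secret is revealed per round, as in lower bounds for convex optimization [N94, GKNS21].

The only outside result we use is the Chernoff bound [JLR00, Theorems 2.1 and 2.10]: if $X$ is binomial or hypergeometric with mean $\mu$, then
$$\Pr[X\le\mu/2]\le e^{-\mu/8}.\tag{1}$$

## 2. Systems and cones

Fix positive integers $R$ and $h$, and put $B=\{0,1\}^R$. For a finite set $J$, a vertex $y\in B^J$ consists of *blocks* $y_j\in B$. We write $y[i]$ for a single bit and $\operatorname{dist}$ for Hamming distance. Integer vectors are compared lexicographically.

### Systems

Consider a map $y\mapsto(t(y),\varphi(y))$ on $B^J$. Here $t(y)\in B^J$ is the *target*, and the *potential* $\varphi(y)$ is an integer vector of fixed length. A *step* from $y$ flips one bit in which $y$ differs from $t(y)$. The map is a *system* if it satisfies two conditions.

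- **(U)** Any two distinct vertices $y,y'$ have a *witness*: a bit $i$ with $y[i]\ne y'[i]$ and $t(y)[i]=t(y')[i]$.
- **(A)** If $y\to y'$ is a step, then either $\varphi(y')<\varphi(y)$, or both $t(y')=t(y)$ and $\varphi(y')=\varphi(y)$.

**Lemma 3.** The steps of a system form an AUSO in which $y$ has outdegree $\operatorname{dist}(y,t(y))$. The injective function
$$f(y)=\bigl(\varphi(y),\ \operatorname{dist}(y,t(y)),\ y\bigr)$$
decreases along every step.

*Proof.* Applied to adjacent vertices, (U) says that exactly one direction of each edge is a step. By (A), $f$ decreases along steps. So the orientation is acyclic, and every face has a sink. Two distinct sinks of one face would each agree with their own targets on every bit where the two differ. They would then have no witness. ∎

### Cones

A set $P\subseteq B$ is *star-shaped about* $k\in B$ if it is closed under changing a bit to agree with $k$. An example is $\operatorname{Ball}(k,d)=\{x:\operatorname{dist}(x,k)\le d\}$.

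For a subcube $F\subseteq B$, let $F^k$ be the subcube obtained by freeing every fixed bit whose value agrees with $k$. We regard a point as a subcube. Thus $x^t$ fixes exactly the bits where $x$ differs from $t$, to their values in $x$, and it has codimension $\operatorname{dist}(x,t)$.

For $t\in B$ and $Q\subseteq B$, define the *cone*
$$t*Q=\{x\in B:\ x^t\cap Q\ne\emptyset\}.$$
It is the union of all shortest paths from $t$ to points of $Q$. In particular, $t*\emptyset=\emptyset$.

**Lemma 4.**

(a) The cone $t*Q$ contains $Q$, is monotone in $Q$, and is star-shaped about $t$.

(b) Let $P$ be star-shaped about $k$. Then $k*P=P$. For every $t$, the cone $t*P$ is closed under flipping any bit in which $t$ and $k$ differ.

(c) The set $P=\operatorname{Ball}(k,d)\cup(k*Q)$ is star-shaped about $k$. A subcube $F$ meets $P$ if and only if $\operatorname{codim}F^k\le d$ or $F^k$ meets $Q$. In particular, $\operatorname{Ball}(t,d)\subseteq t*P$ for every $t$.

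*Proof.* (a) Monotonicity is clear. We have $x\in x^t$, and changing a bit of $x$ to agree with $t$ enlarges $x^t$.

(b) If $z\in x^k\cap P$, then $x$ is obtained from $z$ by changing bits to agree with $k$. So $x\in P$, which proves $k*P=P$.

Now let $z\in x^t\cap P$, and obtain $x'$ from $x$ by flipping a bit $i$ with $t[i]\ne k[i]$. If $x'[i]=t[i]$, apply (a). Otherwise $x'[i]=k[i]$, and setting bit $i$ of $z$ to $k[i]$ gives a point of $(x')^t\cap P$.

(c) Both parts of $P$ are star-shaped about $k$. Hence $F$ meets $P$ if and only if the point $z\in F$ closest to $k$ lies in $P$. Since $z^k=F^k$, the criterion follows. It shows that every subcube of codimension at most $d$ meets $P$, which gives the last claim. ∎

**Definition.** Let $Q=(Q_j)_{j\in J}$ be a family of subsets of $B$. A system is *$Q$-flat* if it satisfies:

- **(F)** If $y,y'$ differ only in block $j$ and $y_j,y'_j\in t_j(y)*Q_j$, then $t(y')=t(y)$ and $\varphi(y')=\varphi(y)$.

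## 3. Switching groups to new targets

Throughout this section, fix:

- keys $k=(k_j)_{j\in I}\in B^I$;
- sets $P_j\subseteq B$, each star-shaped about $k_j$;
- a $P$-flat system $(t,\varphi)$ on $B^I$;
- a partition of $I$ into *groups*.

For $y\in B^I$, put
$$C(y)=\{j\in I:\ y_j\in t_j(y)*P_j\}.$$
A group $G$ is *open* at $y$ if at most $h$ of its blocks have $y_j\notin P_j$. It is *active* at $y$ if $|G\setminus C(y)|\le h$. Every open group is active, because $P_j\subseteq t_j(y)*P_j$.

Let $S(y)$ be the set of $j\in C(y)$ that lie in an active group. The *switched map* is
$$
\hat t_j(y)=\begin{cases}k_j,&j\in S(y),\\ t_j(y),&j\notin S(y),\end{cases}
\qquad
\hat\varphi(y)=\bigl(\varphi(y),\ |I|-|S(y)|\bigr).
\tag{2}
$$

**Lemma 5.**

(i) The switched map is a system.

(ii) If $G$ is not open at $y$, then more than $h$ blocks $j\in G$ satisfy $y_j\notin\hat t_j(y)*P_j$.

(iii) Suppose $k_j*Q_j\subseteq P_j$. If $y,y'$ differ only in block $j$ and $y_j,y'_j\in\hat t_j(y)*Q_j$, then $\hat t$, $\hat\varphi$ and the set of open groups are the same at $y$ and $y'$.

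*Proof.* We use the following observation repeatedly.

> $(\ast)$ If $y,y'$ differ only in block $j$ and $y_j,y'_j\in t_j(y)*P_j$, then $t,\varphi,C,S,\hat t,\hat\varphi$ are all the same at $y$ and $y'$.

For $t$ and $\varphi$ this is flatness. It then follows for $C$, and $t,\varphi,C$ determine the rest.

*(i), condition (U).* Let $D(y)$ be the set of bits where $\hat t(y)$ and $t(y)$ differ. Let $\Gamma(y)$ be the subcube through $y$ whose free bits are $D(y)$.

Each bit of $D(y)$ lies in a block $j\in C(y)$, at a position where $t_j(y)$ and $k_j$ differ. By Lemma 4(b) and $(\ast)$, flipping it changes neither $t$ nor $\hat t$, and hence does not change $D$. Repeating this shows that $t$ and $\hat t$ are constant on $\Gamma(y)$.

Let $y\ne y'$. If $\Gamma(y)$ meets $\Gamma(y')$, then $\hat t(y)=\hat t(y')$, and any differing bit is a witness.

Otherwise, choose $z\in\Gamma(y)$ and $z'\in\Gamma(y')$ that agree on $D(y)\cup D(y')$. They are distinct, so they have a witness $i$ for $t$. This bit lies outside $D(y)\cup D(y')$. Therefore $y[i]=z[i]\ne z'[i]=y'[i]$, and
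$$\hat t(y)[i]=t(z)[i]=t(z')[i]=\hat t(y')[i].$$

*(i), condition (A).* Let $y\to y'$ be a step for $\hat t$, in block $j$.

Suppose $j\in C(y)$. The flipped bit either belongs to $D(y)$ or is changed to agree with $t(y)$. By Lemma 4(a,b), $y'_j$ stays in $t_j(y)*P_j$, so $(\ast)$ applies.

Suppose $j\notin C(y)$. Then $y\to y'$ is also a step for $t$. If $\varphi$ decreases, so does $\hat\varphi$. Otherwise $t$ and $\varphi$ are unchanged, so $C(y')\supseteq C(y)$ and $S(y')\supseteq S(y)$. If $S$ grows, $\hat\varphi$ decreases. If it does not, $\hat t$ and $\hat\varphi$ are unchanged.

*(ii).* If $G$ is not active, the blocks of $G\setminus C(y)$ have the required property, and there are more than $h$ of them.

If $G$ is active, consider any of its more than $h$ blocks with $y_j\notin P_j$. If $j\notin C(y)$, it has the property. If $j\in C(y)$, then $j\in S(y)$ and $\hat t_j(y)*P_j=k_j*P_j=P_j$, so again it has the property.

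*(iii).* If $j\in S(y)$, then
$$y_j,y'_j\in k_j*Q_j\subseteq P_j\subseteq t_j(y)*P_j.$$
So the same groups are open at both vertices, and $(\ast)$ applies.

If $j\notin S(y)$, then $y_j,y'_j\in t_j(y)*Q_j\subseteq t_j(y)*P_j$, because $Q_j\subseteq P_j$. Again $(\ast)$ applies. Now $j\in C\setminus S$ at both vertices, so its group is active at neither and hence open at neither. The other groups are unaffected. ∎

## 4. The construction

Fix integers $L,h\ge1$. For $0\le\ell\le L$, put
$$K_\ell=4^{L-\ell},\qquad d_\ell=hK_\ell,\qquad m_\ell=2^\ell d_0,\qquad R=4d_0.$$
An instance of level $\ell$ has $m_\ell$ blocks. The final dimension is
$$N=m_LR=4\cdot32^Lh^2.$$
For $\ell\ge1$, we have $d_{\ell-1}=4d_\ell$ and $2K_\ell\le m_{\ell-1}\le N/8$. Also, $m_{\ell-1}/(2K_\ell)=8^\ell h/4$ is an integer.

### Seeds

A *seed of level 0*, also called a *leaf*, is a uniformly random point $a\in B^{m_0}$.

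For $\ell\ge1$, a *lock of level $\ell$* consists of two independent parts:

- uniformly random keys $k\in B^{m_{\ell-1}}$;
- a uniformly random ordered partition of $[m_{\ell-1}]$ into $2K_\ell$ groups $G_1,\dots,G_{2K_\ell}$ of equal size.

A *seed of level $\ell$* is a list
$$\omega=(\omega_1,\kappa_1,\ \omega_2,\kappa_2,\ \dots,\ \omega_{K_\ell},\kappa_{K_\ell}).\tag{3}$$
Each $\omega_e$ is a seed of level $\ell-1$, each $\kappa_e$ is a lock of level $\ell$, and all of them are independent.

### Evaluation

Take a seed $\omega$ of level $\ell$, an arbitrary family $Q=(Q_j)_{j\in[m_\ell]}$ of subsets of $B$, and a vertex $y\in B^{m_\ell}$. We define a pair $E_\ell(\omega,Q;y)$, consisting of a target and a potential. The family $Q$ carries the information about enclosing levels. At the top level all its sets will be empty.

At level 0, the target is the leaf $a$ and the potential is the empty vector.

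At level $\ell\ge1$, write $K=K_\ell$, $d=d_\ell$ and $m=m_{\ell-1}$. Start with $J=[2m]$, with every block target equal to $0^R$, and with $c_1=\dots=c_K=0$. For $e=1,\dots,K$, and as long as $|J|\ge m$, perform **stage $e$**:

1. Let $I$ consist of the $m$ smallest elements of $J$, identified with $[m]$ in increasing order. Take the keys and groups on $I$ from $\kappa_e$, and put
$$P_j=\operatorname{Ball}(k_j,d)\cup(k_j*Q_j)\qquad(j\in I).\tag{4}$$
As in Section 3, a group is open if at most $h$ of its blocks have $y_j\notin P_j$.

2. If some group is open, let $G_g$ be the first one, and set $c_e=g$. *Claim* the groups $G_1,\dots,G_g$: give each of their blocks $j$ the target $k_j$, and remove it from $J$. The stage is *passed*.

3. If no group is open, compute $E_{\ell-1}(\omega_e,P;y_I)$ and switch it by (2), obtaining $(\hat t,\hat\varphi)$. Give the blocks of $I$ the targets $\hat t$, and set $c_e=2K+1$. Return the current targets with the potential $(c_1,\dots,c_K,\hat\varphi)$. The evaluation *stops* at this stage.

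If the loop ends without stopping, return the current targets with the potential $(c_1,\dots,c_K,0,\dots,0)$, padded to the same length.

**Proposition 6.** For all $\ell$, $\omega$ and $Q$, the map $E_\ell(\omega,Q;\cdot)$ is a $Q$-flat system.

*Proof.* We use induction on $\ell$. A constant map satisfies (U), (A) and (F), which settles level 0.

For $\ell\ge1$, let $E^{e,J}$ be the part of the evaluation that starts at stage $e$ with unclaimed set $J$. It reads only $y_J$. It returns the targets on $J$ and the potential with its first $e-1$ entries omitted. We show by downward induction on $e$ that $E^{e,J}$ is a $Q$-flat system on $B^J$, for every $J$.

If $e=K+1$ or $|J|<m$, the map is constant. Otherwise, $E_{\ell-1}(\omega_e,P;\cdot)$ is a $P$-flat system by induction, so Lemma 5 applies to it.

Let $Z$ be the set of vertices with an open group at stage $e$. For $y\in Z$, let $g(y)$ be the index of the first open group, and put $U(y)=G_1\cup\dots\cup G_{g(y)}$. Then $E^{e,J}$ has the following form.

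- For $y\notin Z$, it is the switched system on $I$, with target zero on $J\setminus I$. Its potential has a fixed prefix that begins with $2K+1$.
- For $y\in Z$, it has target $k$ on $U(y)$ and is given by $E^{e+1,J\setminus U(y)}$ on the other blocks. Its potential has the prefix $g(y)\le2K$.

For $y\in Z$, changing blocks outside $U(y)$ preserves both membership in $Z$ and the value of $g$.

*Condition (U).* Let $y\ne y'$.

If neither vertex is in $Z$ and $y_I\ne y'_I$, use Lemma 5(i). If neither is in $Z$ and $y_I=y'_I$, any differing bit is a witness.

If both are in $Z$, assume $g(y)\le g(y')$. Both have target $k$ on $U(y)$, so any differing bit there is a witness. If they agree on $U(y)$, then $g(y)=g(y')$, and the induction on $e$ gives a witness.

Finally, let $y\notin Z$ and $y'\in Z$, and put $G=G_{g(y')}$. At most $h$ blocks of $G$ have $y'_j\notin P_j$. By Lemma 5(ii), there is therefore a block $j\in G$ with
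$$y_j\notin\hat t_j(y_I)*P_j
\qquad\text{and}\qquad
y'_j\in P_j\subseteq\hat t_j(y_I)*P_j.$$
By Lemma 4(b), $y_j$ and $y'_j$ differ in a bit where $\hat t_j(y_I)$ agrees with $k_j$. The target of block $j$ at $y'$ is $k_j$, so this bit is a witness.

*Condition (A).* Let $y\to y'$ be a step.

Suppose $y\in Z$. A step outside $U(y)$ is handled by the induction on $e$. A step inside $U(y)$ moves a block towards its key. Since the sets $P_j$ are star-shaped, $G_{g(y)}$ stays open. So either $g$ decreases, or the whole output is unchanged.

Suppose $y\notin Z$. If $y'\in Z$, the first entry of the potential decreases. If $y'\notin Z$, a step in $I$ is handled by Lemma 5(i), and a step outside $I$ leaves the output unchanged.

*Condition (F).* Let $y,y'$ and $j$ be as in (F).

Suppose $y\in Z$. If $j\notin U(y)$, use the induction on $e$. If $j\in U(y)$, then $y_j,y'_j\in k_j*Q_j\subseteq P_j$. The same groups are open at both vertices, so the output is unchanged.

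Suppose $y\notin Z$. If $j\notin I$, the output is unchanged. If $j\in I$, Lemma 5(iii) shows that $y'\notin Z$ and that the output is unchanged. ∎

At level $\ell$, call a block *far* if its distance from its target exceeds $d_\ell$. The next lemma is where the shared budget of space is used.

**Lemma 7.** If an evaluation at level $\ell\ge1$ passes fewer than $K_\ell$ stages, then at least $d_\ell$ blocks are far.

*Proof.* Recall that $d=hK$.

Suppose the evaluation stops at some stage. None of the $2K$ groups of that stage is open. By Lemma 5(ii), each has more than $h$ blocks with $y_j\notin\hat t_j*P_j$. By Lemma 4(c), these blocks are far.

Otherwise, the loop ended because $|J|<m$. More than $m$ blocks were then claimed, and hence more than $2K$ groups. These groups are pairwise disjoint. Each passed stage claimed exactly one open group, so more than $K$ claimed groups were not open. Each of those has more than $h$ blocks with target $k_j$ and with $y_j\notin P_j\supseteq\operatorname{Ball}(k_j,d)$. These blocks are far. ∎

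## 5. A query advances by at most one leaf

Put $\rho=e^{-h/4}$. By (1), if $X$ is binomial or hypergeometric and $b\ge h$, then
$$\mathbb E X\ge2b\quad\Longrightarrow\quad\Pr[X\le b]\le\rho.\tag{5}$$

A random set $Q\subseteq B$ is *$(d,\eta)$-elusive* if every fixed subcube of codimension greater than $d$ meets it with probability at most $\eta$.

**Lemma 8.** Let $Q$ be $(d,\eta)$-elusive, with $d\ge h$. Let $k\in B$ be uniform and independent of $Q$. Then $\operatorname{Ball}(k,d)\cup(k*Q)$ is $(4d,\eta+\rho)$-elusive.

*Proof.* Fix a subcube $F$ of codimension $c>4d$. The codimension of $F^k$ is binomial with mean $c/2$, so it is at most $d$ with probability at most $\rho$. Conditioned on any $k$ for which it exceeds $d$, the subcube $F^k$ meets $Q$ with probability at most $\eta$. Now apply Lemma 4(c). ∎

A *probe* is a question of the form "does the subcube $F$ meet $Q_j$?"

**Lemma 9.** Given $\omega$ and $y$, the evaluation of $E_\ell(\omega,Q;y)$ can be carried out by accessing $Q$ only through at most $N/8$ adaptive probes, each of codimension greater than $d_\ell$.

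*Proof.* Level 0 needs no probes. At level $\ell\ge1$, the family $Q$ enters only through the sets $P_j$ of (4), and these are accessed only through probes:

- finding the open groups takes $m_{\ell-1}$ probes per stage;
- there is at most one recursive call, and it accesses $P$ through probes by induction;
- computing $C$ after that call takes $m_{\ell-1}$ probes.

By Lemma 4(c), a probe of $P_j$ with $F$ has the answer "yes" if $\operatorname{codim}F^{k_j}\le d_\ell$. Otherwise it is equivalent to one probe of $Q_j$ with $F^{k_j}$, whose codimension exceeds $d_\ell$.

The total number of probes is therefore at most
$$\sum_{i=1}^{\ell}2K_im_{i-1}=16^Lh\sum_{i=1}^{\ell}2^{-i}\le N/8.\qquad\blacksquare$$

Expand the list (3) recursively, keeping its order. The result is a list of independent leaves and locks, with
$$T_\ell=K_1K_2\cdots K_\ell$$
leaves, where $T_0=1$. Let $\omega_{<u}$ consist of all items before the $u$-th leaf. Let $\omega_{\le u}$ consist of these items together with that leaf. Each lock comes after the subseed it encloses. So none of the locks enclosing the $u$-th leaf belongs to $\omega_{\le u}$.

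**Proposition 10.** For each $\ell$ and each $u\in[T_\ell]$, there is a function $\widetilde E_{\ell,u}(\omega_{\le u};y)$ with the following property.

Fix $y$ and $\omega_{<u}$, and draw the rest of $\omega$ at random. Let $Q$ be a random family, independent of $\omega$, in which every $Q_j$ is $(d_\ell,(L-\ell)\rho)$-elusive. Then, with probability at least $1-(\ell+1)LN\rho$, both of the following hold:

1. $E_\ell(\omega,Q;y)=\widetilde E_{\ell,u}(\omega_{\le u};y)$;
2. at least $d_\ell$ blocks of $y$ are far.

*Proof.* We use induction on $\ell$.

At level 0, let $\widetilde E_{0,1}=E_0$, which depends only on the leaf $a$. Each distance $\operatorname{dist}(y_j,a_j)$ is binomial with mean $2d_0$. By (5), all $m_0=d_0$ blocks are far, except with probability at most $m_0\rho\le LN\rho$.

Now let $\ell\ge1$, and write $K=K_\ell$ and $m=m_{\ell-1}$. Suppose the $u$-th leaf of $\omega$ is the $v$-th leaf of $\omega_e$.

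*Definition of $\widetilde E_{\ell,u}$.* Run stages $1,\dots,e-1$ with every $Q_j$ replaced by the empty set. Call this the *trial run*. It depends only on $y$ and $\omega_{<u}$.

If the trial run stops, or leaves $|J|<m$, return the output of that evaluation.

Otherwise, the trial run determines the set $I$ for stage $e$. Stop at that stage as in step 3, with two changes: replace the recursive call by
$$(\tilde t,\tilde\varphi)=\widetilde E_{\ell-1,v}\bigl((\omega_e)_{\le v};y_I\bigr),$$
and take $S=\emptyset$ in (2). The resulting output depends only on $y$ and $\omega_{\le u}$.

*The earlier stages.* The probes made by the trial run form a fixed list, and all of them are answered "no". Let $\mathcal B_1$ be the event that one of them has the answer "yes" for the true family $Q$. By Lemma 9 and elusiveness,
$$\Pr[\mathcal B_1]\le LN\rho/8.$$
Outside $\mathcal B_1$, the true evaluation coincides with the trial run before stage $e$.

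Suppose the trial run never reaches stage $e$. Then, outside $\mathcal B_1$, conclusion 1 holds. Conclusion 2 follows from Lemma 7, because at most $e-1<K$ stages are passed.

*Stage $e$.* Suppose instead that the trial run reaches stage $e$. Its set $I$ is fixed. Define $P=(P_j)_{j\in I}$ by (4), using this $I$, the lock $\kappa_e$ and the true family $Q$.

The family $P$ is independent of $\omega_e$. By Lemma 8, each $P_j$ is $(d_{\ell-1},(L-\ell+1)\rho)$-elusive. Let $\mathcal B_2$ be the event that one of the two conclusions fails for $E_{\ell-1}(\omega_e,P;y_I)$ and the leaf $v$. By induction,
$$\Pr[\mathcal B_2]\le\ell LN\rho.$$

Put
$$W=\{j\in I:\ \operatorname{dist}(y_j,\tilde t_j)>d_{\ell-1}\}.$$
The only randomness in $\tilde t$ and $W$ is the $u$-th leaf. They are therefore independent of $P$ and of the partition in $\kappa_e$.

Let $\mathcal B_3$ be the event that $y_j\in\tilde t_j*P_j$ for some $j\in W$. For such a block, the subcube $(y_j)^{\tilde t_j}$ has codimension greater than $d_{\ell-1}$ and meets $P_j$. Conditioning on the leaf and using elusiveness gives
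$$\Pr[\mathcal B_3]\le mL\rho\le LN\rho/8.$$

Let $\mathcal B_4$ be the event that $|W|\ge d_{\ell-1}$ and some group contains at most $h$ elements of $W$. Given such a set $W$, the size of its intersection with each group is hypergeometric, with mean at least $d_{\ell-1}/(2K)=2h$. By (5),
$$\Pr[\mathcal B_4]\le2K\rho\le N\rho/8.$$

Suppose none of the four events occurs. The true evaluation reaches stage $e$ with the same $I$. Moreover, $E_{\ell-1}(\omega_e,P;y_I)=(\tilde t,\tilde\varphi)$ and $|W|\ge d_{\ell-1}$. Every group contains more than $h$ elements of $W$, and none of these lies in $C$. So no group is active, no group is open, and $S=\emptyset$.

The evaluation therefore stops at stage $e$ with output $\widetilde E_{\ell,u}$. This is conclusion 1, and Lemma 7 gives conclusion 2. The four probabilities sum to at most $(\ell+1)LN\rho$. ∎

## 6. The lower bounds

**Theorem 11.** Let $L,h\ge1$ be integers, and put
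$$N=4\cdot32^Lh^2,\qquad T=2^{L(L-1)},\qquad\varepsilon=N^2e^{-h/4}.$$
There is a distribution on completely unimodal functions on $\{0,1\}^N$, with values of $O(N\log N)$ bits, with the following property. Suppose an algorithm uses fewer than $T$ rounds, each of at most $w\ge1$ parallel queries. Then it outputs a vertex of outdegree at most $h^2$ with probability at most $Tw\varepsilon$ if it is classical, and at most $4T^2w\varepsilon$ if it is quantum.

*Proof.* Draw a seed $\omega$ of level $L$, and let every $Q_j$ be empty. Proposition 6 and Lemma 3 give an AUSO and a function $f$. The vector $f(y)$ has $O(N)$ entries, all in $\{0,\dots,N\}$. Read in base $N+1$, it is an integer of $O(N\log N)$ bits.

The seed has $T_L=\prod_{\ell=1}^L4^{L-\ell}=T$ leaves. The true answer $A(y)$ to a query is computed from $y$ and $E_L(\omega,\emptyset;y)$. Let $A_u(y)$ be computed in the same way from $y$ and $\widetilde E_{L,u}(\omega_{\le u};y)$.

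The empty set is $(d_L,0)$-elusive, $d_L=h$, and $L(L+1)\le N$. A vertex with $h$ far blocks has outdegree greater than $h^2$. So Proposition 10 gives, for every $u\le T$ and every $y$,
$$\Pr\bigl[A(y)\ne A_u(y)\ \text{ or }\ \operatorname{outdeg}(y)\le h^2\ \bigm|\ \omega_{<u}\bigr]\le\varepsilon.\tag{6}$$

Let the algorithm use $r<T$ rounds. In its *simulated run*, round $u$ is answered by $A_u$. Its state before round $u$ then depends on the seed only through $\omega_{<u}$. Likewise, its final state depends only on $\omega_{<r+1}$.

*Classical algorithms.* Fix the algorithm's random choices. Apply (6) to each query of the simulated run, and to its output with $u=r+1$. Except with probability $(rw+1)\varepsilon\le Tw\varepsilon$, all simulated answers are correct and the output has outdegree greater than $h^2$. In that case the simulated run is the true run, and the algorithm fails.

*Quantum algorithms.* Let $O$ be the unitary that performs $w$ parallel queries $|y,z\rangle\mapsto|y,z\oplus A(y)\rangle$. Define $O_u$ in the same way from $A_u$. Let $\psi_u$ be the simulated state just before round $u$. Let $\psi_{r+1}$ be the simulated final state and $\psi$ the true final state.

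The operators $O$ and $O_u$ agree on basis states in which none of the $w$ query points has $A(y)\ne A_u(y)$. Since $\psi_u$ is determined by $\omega_{<u}$, (6) shows that its expected squared weight on the remaining basis states is at most $w\varepsilon$. Hence
$$\mathbb E\,\|(O-O_u)\psi_u\|^2\le4w\varepsilon.$$
By telescoping and unitarity,
$$\|\psi-\psi_{r+1}\|\le\sum_{u=1}^r\|(O-O_u)\psi_u\|.$$

Let $\Pi$ project onto outputs of outdegree at most $h^2$. By (6) with $u=r+1$, we have $\mathbb E\|\Pi\psi_{r+1}\|^2\le\varepsilon$. Minkowski's inequality now gives
$$\bigl(\mathbb E\|\Pi\psi\|^2\bigr)^{1/2}\le\sqrt\varepsilon+2r\sqrt{w\varepsilon}\le2T\sqrt{w\varepsilon}.$$
The success probability is $\mathbb E\|\Pi\psi\|^2$, so the bound follows. ∎

**Proof of Theorem 1.** Given $n$ and $h$, put
$$L=\Bigl\lfloor\tfrac15\log\frac{n}{4h^2}\Bigr\rfloor,$$
so that $N\le n$. Add $n-N$ dummy bits $z$ and use the lexicographic value $(f(y),z)$. This function is completely unimodal, because its orientation is the product of the original one with the orientation towards $z=0$. One query to it is simulated by one query to $f$, and padding does not reduce outdegrees.

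For (a), take $h=\lceil\log^3n\rceil$ and $w=1$. Then $L=(1/5-o(1))\log n$, so $T=n^{(1/25-o(1))\log n}$. With fewer than $T$ queries, the success probability is at most $4T^2n^2e^{-h/4}=o(1)$.

For (b), take $h=\lceil n^{(1-\delta)/2}\rceil$ and $w\le e^{h/8}$. Then $h^2\ge n^{1-\delta}$ and $L=(\delta/5)\log n-O(1)$, so $T=n^{(\delta^2/25-o(1))\log n}$. With fewer than $T$ rounds, the success probability is at most $4T^2n^2e^{-h/8}=o(1)$. ∎

**Proof of Corollary 2.** We recall the definitions from [MSW96]. An LP-type problem is a monotone function $\nu$ on the subsets of a constraint set $H$, possibly taking the value $-\infty$. A constraint $x$ *violates* $X$ if $\nu(X\cup\{x\})>\nu(X)$. Nested sets with the same finite value are required to have the same violators.

A *basis* is a set of finite value whose proper subsets all have smaller value. The combinatorial dimension is the largest size of a basis. An algorithm receives an initial basis and must find one of value $\nu(H)$. Given a basis $X$ and a constraint $x$, it may test for violation or compute an optimal basis of $X\cup\{x\}$.

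We use the standard encoding of a completely unimodal function $f$. Put $H=[n]\times\{0,1\}$ and
$$\nu(X)=\max\{-f(y):\ (i,y[i])\in X\text{ for all }i\},$$
where the maximum of the empty set is $-\infty$. This function is monotone.

If $\nu(X)$ is finite, the admissible vertices form a face, and the value identifies the sink $y$ of that face. A constraint $(i,b)$ violates $X$ exactly when $b\ne y[i]$ and the $i$-th edge at $y$ is outgoing. This depends only on $y$, so the problem is LP-type.

Its bases are the sets $\{(i,y[i]):i\in[n]\}$, one for each vertex $y$, and the optimal basis corresponds to the global sink. Take the basis of the vertex $0^n$ as the initial basis. Both primitives at the basis of $y$ are answered by one vertex query at $y$. Theorem 1(a) now applies. ∎

## 7. What remains open

Together with [HZ26], Theorem 1 places the randomized query complexity of AUSOs between $2^{\Omega(\log^2n)}$ and $e^{\sqrt{(2+o(1))n}}$. It does not exclude a quasipolynomial algorithm. Our recursion loses a constant factor per level and gains at most a polynomial factor, so going beyond $n^{O(\log n)}$ would need a further idea. It also remains open whether cycles, or a restriction to deterministic algorithms, make the problem exponentially hard.
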